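\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diag}{diag}

\title{Embedded minimal surfaces near a transverse double curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Using Bi's classification of minimal surfaces of density two \cite{Bi}, we determine how embedded minimal surfaces in a three-manifold can converge to two transverse sheets. Along the double curve they must be modeled on Scherk's singly periodic surfaces, and the density of the handles is, up to one constant, an explicit function of the angle between the sheets. This is a converse to Kapouleas's desingularization construction, and it gives a sharp asymptotic formula for the area.
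\end{abstract}
\maketitle

\section{Introduction}
We study the degeneration of embedded minimal surfaces of bounded area in a Riemannian three-manifold. When the genus is also bounded, the limit is smooth \cite{CS}. When it is not, the simplest singularity that can form is a curve along which two sheets cross. Lawson's surfaces $\xi_{m,1}$ \cite{L} degenerate in this way. So do the Costa--Hoffman--Meeks surfaces, and for these Hoffman and Meeks \cite{HM} found Scherk's singly periodic surface as a blow-up limit. Kapouleas reversed the process, replacing a double curve by a chain of small Scherk surfaces; see \cite{K1} and, for the outline of a construction without symmetry, \cite{K2}.

The converse problem is to decide whether every sequence converging to two transverse sheets has this form. It is the local problem behind the uniqueness questions proposed in \cite{K2}. The difficulty is that varifold convergence gives no information at the scale of the handles. They might gather near a few points or have sizes of different orders. The angle between the sheets might also drift as one passes to smaller scales, perhaps all the way to zero.

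Our main result rules out each of these and identifies the size of the handles. For $0<\alpha<\pi/2$ put
\begin{equation*}
E(\alpha)=-\cos^2\alpha\,\log(\cos^2\alpha)-\sin^2\alpha\,\log(\sin^2\alpha).
\end{equation*}
Where two sheets meet at angle $2\alpha$ we write $E=E(\alpha)$. This is unambiguous, as $E(\alpha)=E(\pi/2-\alpha)$.

\begin{thm}\label{MainThm}
Let $g_i\to g$ smoothly on a three-manifold $N$, and let $\Sigma_i\subset N$ be properly embedded $g_i$-minimal surfaces converging to a varifold $V$. Let $\mathcal D$ be the set of points at which some tangent cone of $V$ is the sum of two distinct planes.
\begin{enumerate}
\item Near each point of $\mathcal D$, $V$ is the sum of two smooth minimal surfaces which cross transversely along $\mathcal D$.
\end{enumerate}
Moreover, for each component $\Gamma$ of $\mathcal D$ there is a single sequence $\eps_i\to0$ so that:
\begin{enumerate}\setcounter{enumi}{1}
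\item If $q_i\in\Sigma_i$ and $q_i\to p\in\Gamma$, then a subsequence of $\eps_i^{-1}(\Sigma_i-q_i)$ converges smoothly, with multiplicity one, to a plane or to a Scherk surface. In the second case the wings are parallel to the two sheets at $p$ and the period is $2\pi/\sqrt{E(p)}$. For every $p\in\Gamma$ there are $q_i\to p$ for which only the second case occurs.
\item As measures in a neighborhood of $\Gamma$,
\[
\eps_i\,|A|^2\,\mathcal H^2\llcorner\Sigma_i\longrightarrow 4\sqrt E\;\mathcal H^1\llcorner\Gamma .
\]
\end{enumerate}
\end{thm}

\begin{rem}
No symmetry, non-degeneracy or compactness is assumed. When the angle is constant, as for a catenoid and a horizontal plane or for the self-shrinking sphere and plane, the handles must equidistribute. We do not prove that the $\Sigma_i$ are unique, and we do not treat triple points or tangential intersections.
\end{rem}

For closed surfaces, Theorem \ref{MainThm} determines the area to first order. Call a closed minimal immersion \emph{integrable} if it lies in a smooth family of minimal immersions whose tangent space is the whole space of Jacobi fields. This includes the case of no Jacobi fields.

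\begin{thm}\label{AreaThm}
Let $S$ be an integrable closed minimal surface immersed in $(N,g)$, whose only self-intersections are disjoint, embedded, transverse double curves $\Gamma_1,\dots,\Gamma_m$, $m\geq1$. Let $\Sigma_i$ be closed embedded minimal surfaces converging to $S$ as varifolds. Put $n_{j,i}=-\frac12\chi(\Sigma_i\cap U_j)$, where $U_j$ is a fixed thin tubular neighborhood of $\Gamma_j$. Then $n_{j,i}\to\infty$ and
\[
\Area(S)-\Area(\Sigma_i)=\frac{1+o(1)}{\pi}\sum_{j=1}^m\frac1{n_{j,i}}\Big(\int_{\Gamma_j}\sqrt E\Big)^2 .
\]
\end{thm}

For two orthogonal great spheres and $\Sigma_i$ of genus $m$, the leading term is $4\pi\log2/(m+1)$. This agrees with the expansion of the area of $\xi_{m,1}$ obtained by Heller, Heller and Traizet \cite{HHT} with loop group methods.

The proofs rely on Bi's theorem \cite{Bi} that the catenoid and Scherk's surfaces are the only connected, properly embedded minimal surfaces in $\R^3$ of density two at infinity. The periodic case is due to Meeks and Wolf \cite{MW}. We recall this theorem in Appendix \ref{ScherkSec}. It lists the possible blow-ups, but does not relate their angles or sizes to $V$ or to one another. Two of our devices have counterparts in \cite{Bi}: continuing the wings across the axis to get an equation in divergence form, and using the first variation along the axis to show that a concentrated quantity is constant.

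The other results we know of in this direction concern the round sphere. Kapouleas and Wiygul \cite{KW} characterize Lawson's surfaces by their symmetries and topology. In \cite{Wil}, a flux is used to control the local period of Scherk limits of Willmore minimizers. In a general manifold there is no conserved flux, and the varying angle exerts a force on the handles. Balancing by the first variation is also how Kapouleas selects the parameters in his constructions. What is new here is that the resulting law is forced on every sequence.

We first prove the law under an upper bound on the size of the handles. A \emph{cross of width $\eps$} is a minimal surface that agrees with two transverse Lipschitz graphs outside the $\eps$-neighborhood of their intersection, its \emph{core}; see Definition \ref{CrossDef}. A Scherk surface has \emph{scale} $\lambda$ if its period is $2\pi\lambda$. A pair of transverse planes is counted as a Scherk surface of scale $0$.

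\begin{thm}\label{BalanceThm}
Let $\Sigma_i$ be crosses of width $\eps_i\to0$, with cores $\gamma_i$, for metrics $g_i$ converging smoothly to $g$. Then a subsequence converges in $\Cyl_{9/10}$ to the sum of two smooth minimal graphs, which cross transversely along a curve $\Gamma$. If $|t_i|\le\frac12$ and $t_i\to t$, then each subsequential limit of $\eps_i^{-1}(\Sigma_i-\gamma_i(t_i))$ is a Scherk surface, of some scale $\lambda\ge0$, parallel to the sheets at $\Gamma(t)$. If $t_i'\to t'$ gives, along the same subsequence, a limit of scale $\lambda'$, then
\begin{equation}\label{LawEq}
\lambda\sqrt{E(\Gamma(t))}=\lambda'\sqrt{E(\Gamma(t'))}.
\end{equation}
\end{thm}

The paper is arranged as follows. In Section \ref{BalanceSec} we approximate a cross by two exactly minimal sheets, closely enough that the wings contribute only $o(\eps)$ to the first variation along the double curve. The handles contribute an explicit term of order $\eps$, and this gives Theorem \ref{BalanceThm}. In Section \ref{MainSec} we attach a scale to each point of the double curve. We use Theorem \ref{BalanceThm} once to show that a Scherk surface appears at this scale, and again to show that the scales at different points are comparable. Theorem \ref{AreaThm} is proved in Section \ref{AppSec}.

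Throughout, $B_r(x)$ is a Euclidean ball in $\R^3$ and $D_r(y)$ a disk in $\R^2$. We identify a surface with its multiplicity one varifold, and rescale in local coordinates. In an integral against a varifold, $\Pi$ is the projection onto the tangent plane and $\Div$ is the tangential divergence. We use the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems as found in \cite{Si}. In particular, varifold convergence of minimal surfaces implies local Hausdorff convergence, and is smooth near points where the limit has density one.

\section{Balancing at the Scale of the Handles}\label{BalanceSec}
Fix $\alpha_0\in(0,\pi/4]$ and put $k=\tan\alpha_0$. Constants $C$ depend only on $k$. We write points of $\R^3$ as $x=(\xi,z,h)$, put $\bar x=(\xi,z)$, and let $g_0$ be the Euclidean metric. Set
\[
P_\pm=\{h=\pm k\xi\},\qquad P=P_+\cup P_-,\qquad \Cyl_s=D_s\times(-2s,2s).
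\]
The constant $\sigma>0$ below is small and depends only on $k$.

\begin{defn}\label{CrossDef}
Let $g$ be a smooth metric on $\Cyl_1$ with $\|g-g_0\|_{C^4}\le\sigma$, and let $0<\eps\le\sigma^4$. A properly embedded $g$-minimal surface $\Sigma\subset\Cyl_1$ is a \emph{cross of width $\eps$} if:
\begin{enumerate}
\item $\Area(\Sigma\cap B_s(x))\le 8s^2$ for all $x\in\Cyl_1$ and $s\le1$;
\item there are $\sigma$-Lipschitz functions $v_\pm:\R^2\to\R$, with $|v_\pm(0)|\le\sigma$, so that $\Sigma$ agrees in $\Cyl_1$ with the union of the graphs of $u_\pm=\pm k\xi+v_\pm$, outside the $\eps$-neighborhood of the \emph{core} $\gamma=\{h=u_+=u_-\}$.
\end{enumerate}
\end{defn}
The core is a $C\sigma$-Lipschitz graph over the $z$-axis, and we parameterize it by $z$. For $y\in\R^2$ let $r(y)$ be the distance from $y$ to the projection of $\gamma$.

\subsection{Technical lemmas}
We need three lemmas. The first replaces the two graphs by minimal ones. It will be important that the exponent $2/3$ exceeds $1/2$.

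\begin{lem}\label{ApproxLem}
If $\sigma$ is small and $\Sigma$ is a cross of width $\eps$, then there are $g$-minimal graphs $U_\pm=\pm k\xi+w_\pm$ over $D_{0.93}$ with $\|w_\pm\|_{C^1}\le C\sigma$ so that, on $D_{9/10}$, $d=v_\pm-w_\pm$ satisfies
\begin{gather}
|d|\le C\eps^{2/3},\qquad |d(y)-d(y')|\le C\eps^{2/3}|y-y'|^{1/3},\label{HolderEq}\\
|\nabla d|+r|\nabla^2d|\le C(\eps/r)^{2/3}\quad\text{where } r\ge2\eps.\label{GradEq}
\end{gather}
\end{lem}

\begin{proof}
Let $W$ be the sum of the graphs of $u_\pm$, let $D'=D_{0.95}$, and let $Y_\pm=k\partial_h\mp\partial_\xi$. Note that $Y_\pm$ is tangent to $P_\mp$. We claim that for $\psi\in C_c^\infty(D')$, regarded as a function independent of $h$,
\begin{equation}\label{AlmostEq}
\Big|\int\Div(\psi Y_\pm)\,dW\Big|\le C\int_{\{r<4\eps\}}|\psi|+|\nabla\psi| .
\end{equation}
Let $\psi_\eps$ be the mollification of $\psi$ at scale $\eps$. Let $\zeta$ be a cutoff with $\zeta=1$ on $\{r\le\eps\}$, $\zeta=0$ on $\{r\ge3\eps\}$ and $|\nabla\zeta|\le C/\eps$. Write $\psi=\zeta(\psi-\psi_\eps)+\tilde\psi$. The contribution of the first term obeys \eqref{AlmostEq}, because $\int_{\{r<3\eps\}}|\psi-\psi_\eps|\le\eps\int_{\{r<4\eps\}}|\nabla\psi|$. As $\Sigma$ is stationary, in the contribution of $\tilde\psi$ we may replace $W$ by $W-\Sigma$. This difference lies over $\{r\le\eps\}$, where $\tilde\psi=\psi_\eps$, and it has mass at most $C\eps^2$ over each disk of radius $\eps$. Fubini's theorem now gives \eqref{AlmostEq}.

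Let $L(y,u,p)$ be the area integrand of $g$ for graphs. The first variation of the graph of a Lipschitz function $u$ along $\psi Y_\pm$ is
\begin{equation}\label{VarEq}
\int\big((k\pm u_\xi)L_p\mp L\,e_\xi\big)\cdot\nabla\psi+(kL_u\mp L_\xi)\psi .
\end{equation}
If $u\in W^{2,4}$ this equals $\int(k\pm u_\xi)\mathcal M(u)\psi$, where $\mathcal M(u)=L_u-\Div L_p$. For $g=g_0$ we have $L=\sqrt{1+|p|^2}$, and the derivative of $(k\pm p_1)L_p\mp Le_\xi$ at $p=(p_1,0)$ is $(k\pm p_1)L_{pp}$. The positive definite matrix $L_{pp}$ takes the same value $\mathbf a$ at $(k,0)$ and $(-k,0)$. So the derivative is $2k\mathbf a$ on $P_\pm$ and zero on $P_\mp$.

Hence, by \eqref{AlmostEq} and the Hahn--Banach theorem, $v=(v_+,v_-)$ solves on $D'$ a system
\begin{equation}\label{SystemEq}
\Div(\mathbf a\nabla v)=\Div\big(F(y,v,\nabla v)+T\big)+G(y,v,\nabla v)+T^0 .
\end{equation}
Here $|T|+|T^0|\le C$ and both vanish outside $\{r<4\eps\}$. The functions $F$ and $G$ are smooth, $|F_p|\le C(\sigma+|p|)$, and $G$, $F_y$, $F_v$, $G_v$, $G_p$ are bounded by $C\sigma$. Fix a small $\sigma_0$ and take $\sigma$ much smaller. By truncating their arguments smoothly, we make $F$ and $G$ globally $C\sigma_0$-Lipschitz in $(v,p)$, without changing them where $|v|+|p|\le\sigma_0$. Abbreviate $F[v]=F(y,v,\nabla v)$, and likewise $G[v]$.

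Given $f$ and $f^0$ on $D'$, extend them by zero. Let $\mathcal G(f,f^0)$ be the convolution of $\Div f+f^0$ with the fundamental solution of $\Div(\mathbf a\nabla\,\cdot\,)$. Then $\mathcal G$ and $\nabla\mathcal G$ are bounded in $L^4(D')$, and also in the weaker Morrey norm
\[
\|f\|_*=\sup_{y,s}\Big(\frac1s\int_{D_s(y)\cap D'}|f|^{3/2}\Big)^{2/3}.
\]
Indeed, Calder\'on--Zygmund operators are bounded on Morrey spaces \cite{CF}, and the other kernels involved are locally integrable. So, for $\sigma_0$ small, the contraction principle gives $d\in W^{1,4}(D')$ with
\[
d=\mathcal G\big(F[v]-F[v-d]+T,\ G[v]-G[v-d]+T^0\big).
\]
The set $\{r<4\eps\}\cap D_s(y)$ has area at most $C\eps s$. Absorbing the small terms, we find
\[
\|d\|_{W^{1,4}}\le C\eps^{1/4}\le C\sigma,\qquad \|d\|_*+\|\nabla d\|_*\le C\eps^{2/3}.
\]
The second bound and Morrey's lemma give \eqref{HolderEq}.

The function $w=v-d$ solves \eqref{SystemEq} with $T=0$ and $T^0=0$, and $\|w\|_{W^{1,4}}\le C\sigma$. Its difference quotients solve a linear system whose leading coefficients are within $C\sigma_0$ of $\mathbf a$. The Caccioppoli inequality and the $L^4$ bound for $\nabla\mathcal G$ then give $\|w\|_{W^{2,4}(D_{0.93})}\le C\sigma$. Thus $\|w\|_{C^1}\le C\sigma$ there, and the truncation has no effect. By \eqref{VarEq},
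\[
(k\pm\partial_\xi U_+)\,\mathcal M(U_+)+(k\pm\partial_\xi U_-)\,\mathcal M(U_-)=0 .
\]
The matrix of these two equations is close to $2k$ times the identity. So $U_+$ and $U_-$ are minimal, and therefore smooth.

Finally, let $y\in D_{9/10}$ have $r(y)\ge2\eps$, and put $s=r(y)/100$. On $D_{2s}(y)$ both $u_\pm$ and $U_\pm$ are minimal graphs of bounded slope. Their difference solves a linear elliptic equation whose coefficients have scale invariant bounds on $D_s(y)$. Interior estimates, applied to $d$ minus its mean, give
\[
|\nabla d(y)|+s|\nabla^2d(y)|\le \frac C{s^2}\int_{D_s(y)}|\nabla d|+C\sup|d|\le C(\eps/s)^{2/3}.
\]
This is \eqref{GradEq}.
\end{proof}

Next we compute the stress that a Scherk surface carries in excess of two sheets. In the frame $e_1,e_2,e_3$ of \eqref{ScherkEq}, in which $e_3$ is the direction of the axis, put
\[
\bT=\diag\big(E'(\alpha)\sin2\alpha,\ -E'(\alpha)\sin2\alpha,\ -4E(\alpha)\big).
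\]

\begin{lem}\label{StressLem}
Let $Z$ be a Scherk surface of scale $\lambda\in[0,C]$, with $\alpha$ near $\alpha_0$, and let $K$ be large. Let $W$ be a sum of two $CK^{-2/3}$-Lipschitz graphs, one over each of the planes to which $Z$ is parallel. Suppose $W=Z$ outside the cylinder of radius $CK$ about the axis. Let $\Omega$ be a slab which meets the axis at an angle at least $1/C$, in a segment of length $\ell$. Then
\[
\Big|\int_\Omega\Pi\,d(Z-W)-\ell\lambda\bT\Big|\le C\ell K^{-1/3}+C_K ,
\]
where $C_K$ depends also on $K$.
\end{lem}

\begin{proof}
We take $Z=\lambda\Sch_\alpha$ and use the vectors $\tau_\pm,\nu_\pm$ and the offset $b$ of Appendix \ref{ScherkSec}. Truncate $Z$ and $W$ to $\{|x\cdot\tau_\pm|\le R\}$, where $R$ is a large fixed multiple of $K$. At the cost of an error $C_K$ we may assume $\Omega$ is bounded by planes $x_3=\text{const}$ and, if $\lambda>0$, that these lie at heights in $2\pi\lambda\mathbb Z$. We compute per unit length of the axis.

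On a minimal surface $\int\Pi=\int_\partial x\otimes\eta$, where $\eta$ is the conormal. For the horizontal block, the top and bottom of the truncated $Z$ contribute nothing. The four wings contribute
\[
\sum_\pm2(R\tau_\pm+\lambda b\nu_\pm)\otimes\tau_\pm+O(1/K).
\]
The entry $\Pi_{33}$ integrates to the length of the section $\{x_3=0\}$, up to $O(1/K)$. By \eqref{LengthEq} this is $4R-4\lambda E+O(1/K)$. The mixed entries vanish by symmetry. These formulas plainly hold for $\lambda=0$ as well.

On a graph $s\tau_\pm+x_3e_3+f(s,x_3)\nu_\pm$, the product of $\Pi$ and the area element is
\[
\tau_\pm\otimes\tau_\pm+e_3\otimes e_3+\nabla f\otimes\nu_\pm+\nu_\pm\otimes\nabla f+O(|\nabla f|^2).
\]
The last term contributes $O(RK^{-4/3})=O(K^{-1/3})$. We have $\int_{-R}^Rf_s\,ds=2\lambda b+O(1/K)$. Since $|f|\le C_K$, the total integral of $f_{x_3}$ is at most $C_K$.

Subtracting, the vertical entry is $-4\lambda E$ and the horizontal block is
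\[
-2\lambda b\sum_\pm\tau_\pm\otimes\nu_\pm=2\lambda b\sin2\alpha\,\diag(1,-1).
\]
As $2b=E'(\alpha)$, this proves the lemma.
\end{proof}

The last lemma explains the square root in \eqref{LawEq}.

\begin{lem}\label{AngleLem}
Let two surfaces in a Riemannian three-manifold cross at angle $2\alpha$ along a curve $\Gamma$ with unit tangent $e_3$. Let $Y$ be a vector field tangent to both, with $Y=fe_3$ along $\Gamma$. Then, along $\Gamma$,
\[
\langle\bT,\nabla Y\rangle=-4\sqrt E\;e_3\big(f\sqrt E\big).
\]
\end{lem}

\begin{proof}
Put $a_j=\langle\nabla_{e_j}Y,e_j\rangle$, so $a_3=e_3(f)$. The flow of $Y$ preserves both surfaces. Hence $Y(\alpha)$ may be found by fixing the two tangent planes and varying the metric by its Lie derivative. The planes are the kernels of the covectors $(\mp\sin\alpha,\cos\alpha,0)$, whose normalized inner product is $\cos2\alpha$. Differentiating this product gives $Y(\cos2\alpha)=(a_1-a_2)\sin^22\alpha$. That is, $(a_1-a_2)\sin2\alpha=-2f\,e_3(\alpha)$. Therefore $\langle\bT,\nabla Y\rangle=-2f\,e_3(E)-4E\,e_3(f)$.
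\end{proof}

\subsection{Proof of Theorem \ref{BalanceThm}}
We first identify the blow-ups, and then test stationarity with a field tangent to the minimal sheets of Lemma \ref{ApproxLem}.

\begin{proof}(Theorem \ref{BalanceThm})
Let $S_i$ be the pair of minimal graphs $U_{\pm,i}$ given by Lemma \ref{ApproxLem}. A subsequence converges smoothly over $D_{9/10}$ to a pair $S$ of $g$-minimal graphs. These cross transversely along a curve $\Gamma$, which we parameterize by $z$. The part of $\Sigma_i$ within $2\eps_i$ of the core has area $O(\eps_i)$. So \eqref{HolderEq} and \eqref{GradEq} imply $\Sigma_i\to S$.

Let $Z$ be a limit of $\eps_i^{-1}(\Sigma_i-\gamma_i(t_i))$. It is stationary for the inner product $g(\Gamma(t))$. As $S$ has density at most two, monotonicity shows that the area ratios of $Z$ are at most two. Let $Q$ be the pair of tangent planes of $S$ at $\Gamma(t)$. By \eqref{HolderEq}, each point $x$ of the support of $Z$ is within $C(1+|x|^{1/3})$ of $Q$, and conversely. Thus the tangent cone of $Z$ at infinity is $Q$. By Corollary \ref{LimitCor}, $Z$ is a Scherk surface parallel to $Q$.

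The scale of $Z$ and the distance from its axis to $0$ are at most $C$. Otherwise, dividing by the larger of the two and passing to a limit, we would find a Scherk surface contained in $Q$ but different from $Q$.

It remains to prove \eqref{LawEq}. Fix large numbers $K$ and $M$. By \eqref{GradEq} for nearby points and \eqref{HolderEq} for distant ones, $d$ is $CK^{-2/3}$-Lipschitz on $\{r\ge K\eps_i\}$. Let $d^K$ be an extension to $D_{9/10}$ with the same Lipschitz constant, and let $W_i$ be the sum of the two graphs of $U_{\pm,i}+d_\pm^K$. Then $W_i=\Sigma_i$ outside the $CK\eps_i$-neighborhood of the core. For large $i$ and almost every $z$,
\begin{equation}\label{EnergyEq}
\int\big(|d^K|^2+|\nabla d^K|^2\big)\,d\xi\le C\eps_i^{4/3}+C\int\Big(\frac{\eps_i}{\max(r,K\eps_i)}\Big)^{4/3}d\xi\le C\eps_iK^{-1/3}.
\end{equation}

The differentials of $h-U_{+,i}$, $h-U_{-,i}$ and $z$ are independent. Take the vector field on which they have the values $0$, $0$ and $1$. Multiply it by a fixed function of $z$, and by a cutoff in $\xi$ which equals one near $\Gamma$ and is supported in $|\xi|<1/4$. In this way we get fields $Y_i$, tangent to both sheets of $S_i$, which converge smoothly to a field $Y$ with $Y=E^{-1/2}e_3$ along $\Gamma$. We may assume $t_i\le t_i'$. Put
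\[
\varphi_i(z)=\frac1{M\eps_i}\int_{t_i}^{t_i'}\mathbf 1_{[s,s+M\eps_i]}(z)\,ds,\qquad X_i=\varphi_i(z)Y_i .
\]

Consider the first variation along $X_i$ of the graph of $U_{\pm,i}+f$. It has the form
\[
\int\varphi_i\,\Phi_0(y,f,\nabla f)+\varphi_i'\,\Phi_1(y,f,\nabla f),
\]
where $\Phi_0$ and $\Phi_1$ are smooth, uniformly in $i$. Its terms of order zero and one in $f$ vanish. For smooth $f$ this holds because the mean curvature of the graph and the normal component of $X_i$ both vanish at $f=0$. It follows for Lipschitz $f$ by approximation. As $\int(|\varphi_i|+|\varphi_i'|)\,dz\le3$ and $\Sigma_i$ is stationary, \eqref{EnergyEq} gives
\begin{equation}\label{SmallEq}
\Big|\int\Div X_i\,d(\Sigma_i-W_i)\Big|\le C\eps_iK^{-1/3}.
\end{equation}

The integral in \eqref{SmallEq} equals $\eps_i\big(I_i(t_i)-I_i(t_i')+\int_{t_i}^{t_i'}J_i(s)\,ds\big)$, where
\begin{align*}
I_i(s)&=\frac1{M\eps_i^2}\int_{\{s<z<s+M\eps_i\}}\langle\Pi\nabla z,Y_i\rangle\,d(\Sigma_i-W_i),\\
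J_i(s)&=\frac1{M\eps_i^2}\int_{\{s<z<s+M\eps_i\}}\langle\Pi,\nabla Y_i\rangle\,d(\Sigma_i-W_i).
\end{align*}
Suppose $s_i\to s$ and the blow-ups of $\Sigma_i$ at $\gamma_i(s_i)$ converge to a Scherk surface of scale $\lambda_s$. After passing to a subsequence, the blow-ups of $W_i$ converge locally uniformly, as graphs, to some $W$ as in Lemma \ref{StressLem}. Their gradients converge only weakly. However, the terms of $I_i$ and $J_i$ that are affine in $\nabla d^K$ pass to the limit, and the others contribute $O(K^{-1/3})$.

We apply Lemma \ref{StressLem} with $\ell=M/dz(e_3)$. Up to an error of at most $CK^{-1/3}+C_K/M+o(1)$, it gives
\[
I_i(s_i)\approx\frac{\lambda_s\langle\bT\nabla z,Y\rangle}{dz(e_3)}=-4\lambda_s\sqrt{E(\Gamma(s))},\qquad
J_i(s_i)\approx\frac{\lambda_s\langle\bT,\nabla Y\rangle}{dz(e_3)}=0 .
\]
The last equality is Lemma \ref{AngleLem}. Since $s_i$ was arbitrary, the bound on $J_i$ is uniform. So \eqref{SmallEq} shows that the two sides of \eqref{LawEq} differ by at most $CK^{-1/3}+C_K/M$. Let $M\to\infty$ and then $K\to\infty$.
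\end{proof}

\begin{rem}\label{TwoRem}
The half-angle along $\Gamma$ is within $C\sigma$ of $\alpha_0$. Taking $\sigma$ small, \eqref{LawEq} implies $\lambda\le2\lambda'$.
\end{rem}

\section{Proof of Theorem \ref{MainThm}}\label{MainSec}

\subsection{Scale of the handles}
Fix $\sigma$ as above and put $r_0=10^{-3}$. The constant $\delta\in(0,\sigma)$ will be small, depending only on $k$. In this subsection $C$ is independent of $\delta$.

Let $\Sigma\subset B_4$ be properly embedded and minimal for a smooth metric with $\|g-g_0\|_{C^4}\le\delta$. We call $\Sigma$ \emph{admissible} if:
\begin{enumerate}
\item $\Area(\Sigma\cap B_s(x))\le\frac94\pi s^2$ for $x\in B_2$ and $s\le1$;
\item for some $\mu\le\delta^2$, $\Sigma\cap B_2$ lies within $\mu$ of $P$, and $P\cap B_2$ lies within $\mu$ of $\Sigma$;
\item in $B_2\cap\{|\xi|\ge1/8\}$, $\Sigma$ is a single smooth graph near each half-plane of $P$.
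\end{enumerate}
By monotonicity and Allard's theorem, $\Sigma$ is admissible once it is close enough to $P$ as a varifold.

Write $c^\perp$ for the component of $c\in\R^3$ orthogonal to the $z$-axis, and put
\[
\mathcal K(c,\rho)=\{x:\dist(x,P+c)\le\delta|x-c|+\rho\}.
\]

\begin{defn}\label{ScaleDef}
For $\Sigma$ admissible and $|t|\le1/2$, let $\rho(t)$ be the least $\rho\ge0$ for which $\Sigma\cap B_2\subset\mathcal K(c,\rho)$ for some $c$ with $z(c)=t$ and $|c^\perp|\le1/10$. We call $\rho(t)$ the \emph{scale of the handles} at height $t$, and fix such a \emph{center} $c(t)$.
\end{defn}
Clearly $\rho\le\mu$. Moving $c$ parallel to the axis shows that $\rho$ is $\delta$-Lipschitz.

\begin{lem}\label{ConeLem}
For $\delta$ small, $|c(t)^\perp|\le C\mu$. Moreover, let $Z$ be a Scherk surface of scale $\lambda$ parallel to $P$, for an inner product within $\delta$ of $g_0$. If $Z\subset\mathcal K(c,\rho)$, then $\rho\ge\lambda/C$.
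\end{lem}

\begin{proof}
Let $c=c(t)$ and $s=|c^\perp|$. One of the planes, say $P_+$, is at distance at least $s/C$ from its translate by $c$. Consider the two points of $P_+\cap\{z=t\}$ at distance $s$ from the axis. One of them is also at distance at least $s/C$ from $P_-+c$. It is within $2s$ of $c$ and within $\mu$ of $\Sigma$. So $s/C-\mu\le\delta(2s+\mu)+\rho$, and $s\le C(\rho+\mu)$. This proves the first claim.

For the second we may assume $\lambda=1$, $\rho\le1$, and that the axis of $Z$ is the $z$-axis. As $Z$ is within bounded Hausdorff distance of $P$, the same argument gives $|c^\perp|\le C$. No open piece of $Z$ is planar. So, by periodicity and compactness, $Z\cap B_C(c)$ contains a point at distance at least $1/C$ from $P+c$. Hence $1/C\le C\delta+\rho$.
\end{proof}

Let $\xi_t=\xi(c(t))$ and
\[
\Omega_t=\{(\xi,z):\ \max(|z-t|,\rho(t)/\delta)\le|\xi-\xi_t|\le1/4,\ \xi\ne\xi_t\}.
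\]

\begin{lem}\label{WingLem}
For $\delta$ small, the part of $\Sigma\cap B_2$ over $\Omega_t$ consists of two graphs $h=\pm k\xi+v_\pm$ with $|\nabla v_\pm|\le\sigma$. They lie within $C\delta|\xi-\xi_t|$ of $P_\pm+c(t)$. Furthermore, $\rho(t)>0$ and, for $|t-t'|\le1/100$,
\begin{equation}\label{CenterEq}
|c(t)^\perp-c(t')^\perp|\le C\big(\delta|t-t'|+\rho(t)+\rho(t')\big).
\end{equation}
\end{lem}

\begin{proof}
Let $c=c(t)$ and $s=|\xi-\xi_t|$. Over $(\xi,z)\in\Omega_t$, the set $\mathcal K(c,\rho(t))$ lies within $C\delta s$ of $P+c$. Consider the segment over $(\xi,z)$ of length $ks$ centered on $P_\pm+c$. Its endpoints avoid $\Sigma$, so its mod $2$ intersection number with $\Sigma$ is locally constant on $\Omega_t$. This number is one when $s=1/4$. Hence $\Sigma$ meets all of these segments.

Suppose the first claim failed along a sequence $\delta\to0$. Rescale about $c$ by the offending value of $s$. In $B_3$ we obtain a stationary integral varifold supported in $P$. It has constant multiplicity on each of the four half-planes. Each multiplicity is positive by the previous paragraph, and their sum is at most $9/2$ by the area bound. So all equal one. The convergence is then smooth away from the axis, a contradiction.

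If $\rho(t)=0$, both graphs accumulate at $c$, with slopes near $k$ and near $-k$. This is impossible for a smooth, properly embedded surface.

For \eqref{CenterEq} put $l=|t-t'|+(\rho(t)+\rho(t'))/\delta+|c(t)^\perp-c(t')^\perp|$, which is less than $1/12$. The point $(\xi_t+2l,t)$ lies in $\Omega_t\cap\Omega_{t'}$. The two points of $\Sigma$ over it are labeled $\pm$ by their slopes. Each is within $C\delta l$ of both $P_\pm+c(t)$ and $P_\pm+c(t')$. Thus $|c(t)^\perp-c(t')^\perp|\le C\delta l$, and \eqref{CenterEq} follows by absorption.
\end{proof}

\begin{lem}\label{CrossLem}
For $\delta$ small there is $C_1=C_1(k,\delta)$ with the following property. Let $|t_0|\le1/4$ and $R\le r_0$. If $\rho\le\eps$ on $[t_0-R,t_0+R]$ and $C_1\eps/R\le\sigma^4$, then $R^{-1}(\Sigma-c(t_0))\cap\Cyl_1$ is a cross of width $C_1\eps/R$. Before rescaling, its core passes within $C_1\eps$ of $c(t)$ at each height $t\in[t_0-R,t_0+R]$.
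\end{lem}

\begin{proof}
Lemma \ref{WingLem} defines $v_\pm$ on
\[
\mathcal O=\{(\xi,t):|t-t_0|\le R,\ 2\eps/\delta\le|\xi-\xi_t|\le1/8\}.
\]
Take $y=(\xi,t)$ and $y'=(\xi',t')$ in $\mathcal O$, with $s=|\xi-\xi_t|\ge|\xi'-\xi_{t'}|$. If $|y-y'|\le s/4$, the segment joining them lies in $\Omega_t$, and so $|v_\pm(y)-v_\pm(y')|\le\sigma|y-y'|$. Otherwise, Lemma \ref{WingLem} gives
\[
|v_\pm(y)-v_\pm(y')|\le C\delta s+C|c(t)^\perp-c(t')^\perp|\le C\delta|y-y'| .
\]
So $v_\pm$ extend to $\sigma$-Lipschitz functions on $\R^2$. Consider the points at height $t$ with $|\xi-\xi_t|\le2\eps/\delta$ which lie on $\Sigma\cap B_2$ or on one of the two extended graphs. All of them are within $C\eps/\delta$ of $c(t)$. As the graphs are uniformly transverse, so is the point of the core at height $t$. The lemma follows.
\end{proof}

\subsection{Two-sided bounds on the scale}
Now fix $\delta$. In this subsection $\Sigma_i\to P$ in $B_4$, where $\Sigma_i$ is admissible for a metric $g_i$ and the $g_i$ converge smoothly. Then $\rho_i\to0$ and $c_i^\perp\to0$ uniformly. We first show that the sheets do not drift before the scale $\rho_i$ is reached.

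\begin{prop}\label{ScherkProp}
There is $\Lambda=\Lambda(k)$ so that, whenever $|t_i|\le1/4$, a subsequence of $\rho_i(t_i)^{-1}(\Sigma_i-c_i(t_i))$ converges to a Scherk surface parallel to $P$ with scale in $[\Lambda^{-1},\Lambda]$.
\end{prop}

\begin{proof}
Let $r_j=2^{-j}r_0$ and let $m_j$ be the maximum of $\rho_i$ on $[t_i-r_j,t_i+r_j]$; we suppress the dependence on $i$. As $m_j\ge\rho_i(t_i)>0$, there is a least $n\geq0$ with $m_{n+1}>m_n/4$. Then
\[
m_j/r_j\le2^{-j}\beta_i\quad\text{for } j\le n,\qquad\text{where }\beta_i=m_0/r_0\to0 .
\]

Apply Lemmas \ref{CrossLem} and \ref{ApproxLem} at each radius $r_j$ with $j\le n$. In the original coordinates they give functions $v^j_\pm$ and $w^j_\pm$ on disks centered at $y_i=\overline{c_i(t_i)}$. For $j<j'\le n$, the Lipschitz functions $v^j$ and $v^{j'}$ differ by at most $Cm_j$ on $D_{r_{j'}}(y_i)$, as they agree outside a strip of width $Cm_j$. So by \eqref{HolderEq},
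\[
|w^j-w^{j+1}|\le Cr_j(2^{-j}\beta_i)^{2/3}\quad\text{on }D_{0.9r_{j+1}}(y_i).
\]
These are differences of minimal graphs. Interior estimates therefore give $|\nabla w^j-\nabla w^{j+1}|\le C(2^{-j}\beta_i)^{2/3}$ on $D_{0.8r_{j+1}}(y_i)$. Also $w^0\to0$ in $C^1$, because $\Sigma_i\to P$. Summing,
\begin{equation}\label{DriftEq}
\max_{j\le n}\ \sup_{D_{0.8r_j}(y_i)}|\nabla w^j|\to0\quad\text{as }i\to\infty .
\end{equation}

Apply Theorem \ref{BalanceThm} to the crosses at radius $r_n$. By \eqref{DriftEq} their limit is $P$. Let $|s_i-t_i|\le r_n/2$. After passing to a subsequence, $m_n^{-1}(\Sigma_i-c_i(s_i))$ converges to a Scherk surface $Z$ parallel to $P$, of some scale $\lambda\ge0$. We claim
\begin{equation}\label{CompareEq}
\lambda/C\le\liminf\frac{\rho_i(s_i)}{m_n}\le\limsup\frac{\rho_i(s_i)}{m_n}\le C\lambda .
\end{equation}
The lower bound follows from Lemma \ref{ConeLem}. For the upper bound, let $a$ be the point of the axis of $Z$ with $z=0$, so $|a|\le C$. Put $c_i'=c_i(s_i)+m_na$. Let $x\in\Sigma_i\cap B_2$ and $l=|x-c_i'|$, and let $M$ be a large constant. We estimate $\dist(x,P+c_i')$ in four ranges.
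\begin{enumerate}
\item If $l\le Mm_n$, it is at most $(C\lambda+o(1))m_n$, by Hausdorff convergence to $Z$.
\item If $Mm_n\le l\le r_n/10$, use the graphs at radius $r_n$. The point $x$ is within $Cm_n$ of one of them, and $c_i'$ is within $Cm_n$ of both. By \eqref{HolderEq} and \eqref{DriftEq} the distance is at most $(CM^{-2/3}+o(1))l$.
\item If $r_n/10\le l\le r_0/100$, argue in the same way at a radius $r_j\in[10l,20l]$. Here $j\le n$ and $m_j/l\to0$, so the distance is $o(1)l$.
\item If $l\ge r_0/100$, it is $o(1)l$ because $\Sigma_i\to P$.
\end{enumerate}
For $M$ and then $i$ large, the last three bounds are less than $\delta l$. This proves \eqref{CompareEq}.

By the choice of $n$, there are $s_i$ as above with $\rho_i(s_i)>m_n/4$. For these, \eqref{CompareEq} gives $\lambda>0$. By \eqref{LawEq}, the scale is then also positive for the choice $s_i=t_i$. Applying \eqref{CompareEq} to this choice completes the proof.
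\end{proof}

\begin{prop}\label{HarnackProp}
The ratio of the maximum to the minimum of $\rho_i$ on $[-1/8,1/8]$ is bounded independently of $i$.
\end{prop}

\begin{proof}
Call a closed interval $J\subset(-1/4,1/4)$ \emph{bad} if $\max_J\rho_i>4\Lambda^2\min_J\rho_i$, and put $q(J)=|J|/\dist(J,\{\pm1/4\})$. As $\rho_i$ is continuous and positive, the infimum $q_i$ of $q$ over bad intervals is positive. If the proposition fails, subdividing $[-1/8,1/8]$ shows that $q_i\to0$ along a subsequence.

Choose bad intervals $J_i$ with $q(J_i)<2q_i$, and let $2J_i$ be the concentric interval of twice the length. For large $i$, no subinterval of $2J_i$ of length $|J_i|/4$ is bad. So, with $\eps_i=\max_{2J_i}\rho_i$, we have $\rho_i\ge(4\Lambda^2)^{-8}\eps_i$ on $2J_i$.

Let $\rho_i$ attain its maximum and minimum over $J_i$ at $s_i$ and $s_i'$. By Proposition \ref{ScherkProp}, we may assume the blow-ups by $\eps_i^{-1}$ at $c_i(s_i)$ and $c_i(s_i')$ converge to Scherk surfaces of positive scales $\lambda$ and $\lambda'$. As $J_i$ is bad, $\lambda\ge4\lambda'$. If $|J_i|/\eps_i$ is bounded, then \eqref{CenterEq} shows that the two limits are translates, so $\lambda=\lambda'$. Otherwise we may assume $|J_i|/\eps_i\to\infty$. Lemma \ref{CrossLem} with $R=|J_i|$ and Remark \ref{TwoRem} then give $\lambda\le2\lambda'$. Both cases are contradictory.
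\end{proof}

\begin{cor}\label{LocalCor}
There are $\eps_i$, comparable to $\max_{[-1/8,1/8]}\rho_i$, for which conclusions (2) and (3) of Theorem \ref{MainThm} hold in $B_{r_0/4}$, with $\Gamma$ the $z$-axis.
\end{cor}

\begin{proof}
By Proposition \ref{ScherkProp}, the blow-ups at $c_i(0)$ by $\rho_i(0)^{-1}$ approach a compact family of Scherk surfaces. The scale is a continuous, positive function on this family. So we may choose $\eps_i$, comparable to $\rho_i(0)$, so that every limit of $\eps_i^{-1}(\Sigma_i-c_i(0))$ has scale $E(0)^{-1/2}$. Here $E(0)$ is the value of $E$ at the origin.

By Proposition \ref{HarnackProp} and Lemma \ref{CrossLem}, at radius $r_0$ the $\Sigma_i$ are crosses of width a fixed multiple of $\eps_i$. By Theorem \ref{BalanceThm}, every blow-up at points $q_i\to p$ within $O(\eps_i)$ of the core is a Scherk surface of scale $E(p)^{-1/2}$. If instead the distance from $q_i$ to the core is much larger than $\eps_i$, then \eqref{GradEq} shows that the blow-up is a plane. In both cases the convergence is smooth. This proves (2).

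By \eqref{GradEq}, $|A|=O(1+\eps_i^{2/3}r^{-5/3})$ over $\{r\ge K\eps_i\}$ for large $K$. So the integral of $\eps_i|A|^2$ over this region is $O(\eps_i+K^{-7/3})$. Cut the remaining region into slabs of height $M\eps_i$, and apply (2) to each. One period of a Scherk surface has $\int|A|^2=8\pi$, and here it has length $2\pi\eps_i/\sqrt E$. Letting $i$, then $M$, then $K$ tend to infinity gives (3).
\end{proof}

We can now prove the main result.

\begin{proof}(Theorem \ref{MainThm})
Let $p\in\mathcal D$. In suitable normal coordinates at $p$ there are $R_j\to0$ with $R_j^{-1}V\to P$, for some $k$. Fix a large $j$. For large $i$ the surfaces $R_j^{-1}\Sigma_i$ are admissible. Let $a_{i,j}$ be the maximum of their scale $\rho$ on $[-1/8,1/8]$. If $\liminf_ia_{i,j}=0$, then Lemma \ref{CrossLem} and Theorem \ref{BalanceThm} give (1) at $p$.

Suppose instead that $\liminf_ia_{i,j}>0$ for all large $j$. The curvature of the $\Sigma_i$ is unbounded in every neighborhood of $p$, since otherwise $V$ would be supported there on a smooth embedded surface. So we can choose $i(j)$ with $R_j^{-1}\Sigma_{i(j)}\to P$ and $a_{i(j),j}\sup_{B_{1/j}}|A|\to\infty$ on these surfaces. This contradicts the smooth convergence in Corollary \ref{LocalCor}, and proves (1).

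By (1), near any $p\in\Gamma$ there are coordinates, orthonormal at $p$, in which $V=P$. After a dilation the metrics are within $\delta$ of $g_0$. Corollary \ref{LocalCor} then gives (2) and (3) near $p$, for some sequence $\eps_i$.

It remains to see that these sequences match. Suppose (2) holds at one point for both $\eps_i$ and $\eps_i'$. A non-flat limit at either scale and smooth convergence at the other show that $\eps_i/\eps_i'$ is bounded above and below. The two limits then differ by a dilation and have the same period, so $\eps_i/\eps_i'\to1$. As $\Gamma$ is connected, one sequence serves for all of it.
\end{proof}

\section{Applications}\label{AppSec}
We now assume the hypotheses of Theorem \ref{AreaThm}. Let $\eps_{j,i}$ be the sequence that Theorem \ref{MainThm} attaches to $\Gamma_j$. We express the number of handles and the loss of area in terms of it.

\subsection{The number of handles}
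\begin{cor}\label{CountCor}
As $i\to\infty$, $\ \eps_{j,i}\,n_{j,i}\to\frac1{2\pi}\int_{\Gamma_j}\sqrt E$.
\end{cor}
\begin{proof}
The convergence is smooth near $\partial U_j$ and the areas are bounded. The Gauss equation and the Gauss--Bonnet theorem give $8\pi n_{j,i}=\int_{\Sigma_i\cap U_j}|A|^2+O(1)$. Now apply Theorem \ref{MainThm}(3).
\end{proof}

\subsection{The loss of area}
We patch the local approximations together, and use integrability to compare the result with $S$.

\begin{proof}(Theorem \ref{AreaThm})
Put $\eps=\max_j\eps_{j,i}$ and fix a large $K$. Constants may now depend on the sequence, but not on $i$ or $K$. Cover the double curves by finitely many of the charts used above. In each, $\Sigma_i$ is a cross of width comparable to $\eps_{j,i}$. So each sheet has a minimal approximation from Lemma \ref{ApproxLem}, and a Lipschitz approximation $W_i$ from the proof of Theorem \ref{BalanceThm}.

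Write these as graphs of normal sections $w^a$ and $u^a$ over open subsets $O_a$ of the abstract surface $S$. Complete the $O_a$ to a cover with one set away from the double curves. On it, let $w^a=u^a$ be the section whose graph is $\Sigma_i$. With a fixed partition of unity $\chi_a$, put
\[
w=\sum\chi_aw^a,\qquad u=\sum\chi_au^a .
\]

By \eqref{HolderEq}, $w^a-w^{a'}=O(\eps^{2/3})$ on overlaps. Both graphs are minimal and converge smoothly to $S$, so the same bound holds for derivatives on compact subsets. Thus $w\to0$ smoothly, and the mean curvature of its graph is $O(\eps^{2/3})$ in $C^1$. By integrability and the implicit function theorem, this graph is within $O(\eps^{2/3})$ in $C^2$ of a member of the family through $S$. All nearby members are minimal and have the area of $S$. Hence
\[
\Area(\operatorname{graph}w)=\Area(S)+O(\eps^{4/3}).
\]

For large $i$ we have $|u-w|\le C\eps^{2/3}$. By \eqref{EnergyEq}, $\|u-w\|_{W^{1,2}}^2\le C\eps K^{-1/3}$. Expanding the area about $w$ gives
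\[
|\Area(\operatorname{graph}u)-\Area(\operatorname{graph}w)|\le C\eps^{4/3}+C\eps K^{-1/3}.
\]

Finally, the graph of $u$ agrees with $\Sigma_i$ outside the $CK\eps_{j,i}$-neighborhoods of the cores, and $u-w$ is $CK^{-2/3}$-Lipschitz. So we may apply Lemma \ref{StressLem} on long slabs, as in the proof of Theorem \ref{BalanceThm}, and take traces. As $\operatorname{tr}\Pi=2$, $\operatorname{tr}\bT=-4E$ and $\lambda=E^{-1/2}$, we obtain
\[
\Big|\Area(\Sigma_i)-\Area(\operatorname{graph}u)+2\sum_j\eps_{j,i}\int_{\Gamma_j}\sqrt E\Big|\le\big(CK^{-1/3}+o(1)\big)\eps .
\]
Since $K$ is arbitrary,
\[
\Area(S)-\Area(\Sigma_i)=(2+o(1))\sum_j\eps_{j,i}\int_{\Gamma_j}\sqrt E .
\]
Corollary \ref{CountCor} converts this into the stated formula.
\end{proof}

\appendix
\section{Scherk's surfaces and the classification of \cite{Bi}}\label{ScherkSec}
Up to similarity, Scherk's singly periodic surfaces are (see \cite{K2})
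\begin{equation}\label{ScherkEq}
\Sch_\alpha=\Big\{\cos^2\alpha\,\cosh\frac{x_1}{\cos\alpha}-\sin^2\alpha\,\cosh\frac{x_2}{\sin\alpha}=\cos x_3\Big\},\qquad0<\alpha<\frac\pi2 .
\end{equation}
The surface $\Sch_\alpha$ has period $2\pi$ and is symmetric in the three coordinate planes. Its Gauss map has degree one on the quotient, so $\int|A|^2=8\pi$ over one period. Put
\[
\tau_\pm=(\cos\alpha,\pm\sin\alpha,0),\qquad\nu_\pm=(-\sin\alpha,\pm\cos\alpha,0).
\]
The tangent cone at infinity is the pair of planes $Q=\nu_+^\perp\cup\nu_-^\perp$. The translates of $\lambda\Sch_\alpha$ are the \emph{Scherk surfaces of scale $\lambda$ parallel to $Q$}, and the translates of $Q$ are those of scale $0$. Exchanging $x_1$ with $x_2$ and $\alpha$ with $\pi/2-\alpha$ only translates $\Sch_\alpha$ by half a period, so this notion depends only on $Q$.

We need two constants. First, \eqref{ScherkEq} shows that the wing in the direction $\tau_\pm$ converges exponentially to the plane $x\cdot\nu_\pm=b$, where
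\[
b=\sin2\alpha\,\log\cot\alpha=\tfrac12E'(\alpha).
\]
The opposite wing converges to the plane $x\cdot\nu_\pm=-b$.

Second, put $x_1=u\cos\alpha$ and $x_2=v\sin\alpha$. The part of the section $\{x_3=0\}$ in the first quadrant is $\sinh\frac u2=\tan\alpha\cosh\frac v2$. Its length from $v=0$ is
\[
2\operatorname{arsinh}\big(\sin\alpha\sinh\tfrac v2\big)=v+2\log\sin\alpha+O(e^{-v}).
\]
Along it, $x\cdot\tau_+=v+2\cos^2\alpha\,\log\tan\alpha+O(e^{-v})$. The difference of these tends to $-E(\alpha)$. Therefore
\begin{equation}\label{LengthEq}
\operatorname{Length}\big(\Sch_\alpha\cap\{x_3=0,\ |x\cdot\tau_\pm|\le R\}\big)=4R-4E(\alpha)+O(e^{-R}).
\end{equation}

Theorem 1.1 of \cite{Bi} is the following.

\begin{thm}\label{BiThm}
Let $M\subset\R^3$ be a connected, properly embedded minimal surface without boundary, with $\lim_{R\to\infty}\Area(M\cap B_R)/\pi R^2=2$. Then $M$ is a catenoid or a singly periodic Scherk surface.
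\end{thm}

We use it in the following form. The reduction is that of Section 2 of \cite{Bi}; for the parity argument see also \cite{W}.

\begin{cor}\label{LimitCor}
Let $Z$ be a varifold limit of minimal surfaces which are properly embedded in balls exhausting $\R^3$, for metrics converging smoothly to a flat one. Suppose a tangent cone of $Z$ at infinity is the sum $Q$ of two distinct planes. Then $Z$ is a Scherk surface, of some scale $\lambda\ge0$, parallel to $Q$.
\end{cor}

\begin{proof}
If $Z$ has a point of density two, monotonicity shows that it is a cone about that point, and so is a translate of $Q$. Otherwise all densities are less than two. The link of a tangent cone is then a geodesic net of multiplicity one, whose only possible vertices are triple junctions \cite{AA}.

At such a vertex, a further blow-up gives three half-planes as a limit of properly embedded minimal surfaces. The convergence is smooth away from the edge. A circle around the edge would then meet these surfaces transversely in exactly three points, which is impossible.

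So each link is a single great circle and, by Allard's theorem, $Z$ is a smooth, properly embedded surface. It is connected, since otherwise it would consist of two disjoint planes and could not be asymptotic to $Q$. It is not a catenoid, for the same reason. Theorem \ref{BiThm} now applies.
\end{proof}

\end{document}
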